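\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\pt}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ue}{u_\eps}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Eshelby's equation from the elastodynamic Peierls--Nabarro model]{Eshelby's Equation of Motion for Dislocations from the Elastodynamic Peierls--Nabarro Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

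\begin{abstract}
We derive the equation of motion of screw dislocations from the Peierls--Nabarro model with an elastodynamic bulk, that is, from the wave equation in the half-plane with a nonlinear dynamic boundary condition. Starting from $N$ transition layers of width $\eps$, with arbitrary orientations and subsonic velocities, we prove that the solution remains a superposition of Lorentz-contracted layers as long as the layers are separated and subsonic. Their centers follow an explicit delay system, in which each dislocation feels the retarded stress of the others and a self-force that depends on its whole past. This is a relativistic form of the equation proposed by Eshelby in 1953. The error is $\eps^{1/4-o(1)}$, which is smaller than every power of $1/|\ln\eps|$, so the result determines the memory kernel and the core constant as well as the leading logarithmic mass. Frank's relativistic law and Newton's law with Peach--Koehler forces follow as limits. No comparison principle is available and friction may be absent. The proof combines a modulated energy with estimates for the wave radiated by an accelerating core.
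\end{abstract}

\maketitle

\section{Introduction}

Our aim is to determine how dislocations move when the crystal around the slip plane carries elastic waves. We describe, for small $\eps>0$, the solution $\ue=\ue(x,y,t)$, $x\in\R$, $y\ge0$, $t\ge 0$, of
\begin{equation}\label{maineq}
\begin{cases}
\pt_t^2\ue-\Delta\ue=0,& y>0,\\
\eta\eps\,\pt_t\ue-\pt_y\ue+\frac1\eps W'(\ue)=\sigma(x,t),& y=0.
\end{cases}
\end{equation}
Here $W$ is a periodic potential, $\sigma$ is an applied stress, and $\eta\ge0$ is the friction on the slip line $\Gamma:=\{y=0\}$. The shear wave speed is $1$.

\subsection{Background and motivations}
The model of \textsc{Peierls and Nabarro} \cite{Pei,Nab} glues two elastic half-spaces along a slip plane by a periodic misfit energy. A dislocation is a transition of the slip between neighboring wells. When the bulk is in elastic equilibrium and the slip is overdamped, \textsc{Gonz\'alez and Monneau} \cite{GM} proved that the transitions move, as $\eps\to0$, according to
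\begin{equation}\label{overdamped}
\dot z_i=\frac{c_0}{\pi}\sum_{j\ne i}\frac1{z_i-z_j}.
\end{equation}
This has been extended to other fractional orders \cite{DPV}, to opposite orientations and annihilation \cite{PV,vMP}, and to curved fronts \cite{PVa,HP}. \textsc{Gao and Patrizi} \cite{GP} asked how a bulk with its own dynamics affects the motion. They coupled the boundary condition in \eqref{maineq}, with $\eta=1$ and $\sigma=0$, to the heat equation $\eps^a\pt_tu=\Delta u$, $a>0$, and showed that the limit is still \eqref{overdamped}. All these results rest on the comparison principle.

The bulk of a crystal obeys a wave equation, and then the answer is expected to be quite different. \textsc{Frank} \cite{Fra} observed that a moving screw dislocation contracts and gains energy like a relativistic particle. \textsc{Eshelby} \cite{Esh} assumed that the core of the Peierls--Nabarro dislocation is rigid, and found for small velocities an integral equation of motion: the dislocation interacts with all the waves it has emitted. The self-force at higher speeds was computed for prescribed motions in \cite{CM,NM}. A relativistic equation of motion was proposed heuristically and tested numerically in \cite{PDP}, and equations for the position and the width of an assumed core profile were derived in \cite{Pel12,Pel14}. Problem \eqref{maineq} is the bulk form of the dynamic Peierls--Nabarro equation for screw dislocations used in these works; see \cite{Pel10,PJC}. They do not estimate the difference between the assumed profile and the true solution, a question left open explicitly in \cite[Section III]{Pel14}. For rigorous results on steady motion, see \cite{Jos}.

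The closest rigorous results for time-dependent hyperbolic problems concern Ginzburg--Landau equations. Slow vortices obey Newton's law \cite{Jer99,Lin}, and relativistic defects follow timelike surfaces of prescribed mean curvature \cite{Jer11,GSJ,dPJM}. These limit laws have no memory. For the Gross--Pitaevskii equation, a first radiative correction to vortex motion is obtained in \cite{dPJuM}.

In this paper we prove that solutions of \eqref{maineq} obey an equation of Eshelby's type, at all subsonic speeds, with an error that is a power of $\eps$. To our knowledge this is the first rigorous derivation of a law of motion for dislocations from an elastodynamic model. The size of the error matters. The mass of a dislocation is of order $|\ln\eps|$ and the memory is smaller only by a factor $1/|\ln\eps|$, so a leading-order result does not see it.

\subsection{Setting of the problem and main result}
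We assume that
\begin{equation}\label{eq:W}
W\in C^\infty(\R),\quad W(u+1)=W(u),\quad W=0\text{ on }\Z,\quad W>0\text{ on }\R\setminus\Z,\quad \alpha:=W''(0)>0.
\end{equation}
By \cite{CS} there is a unique layer solution $\phi$, with $0<\phi<1$, of
\begin{equation}\label{layer}
\begin{cases}
\Delta\phi=0\ \text{ for } y>0,\qquad \pt_y\phi=W'(\phi)\ \text{ for } y=0,\\
\pt_x\phi>0,\quad \phi(-\infty,0)=0,\quad\phi(+\infty,0)=1,\quad\phi(0,0)=\tfrac12.
\end{cases}
\end{equation}
Write $\phi_0=\phi(\cdot,0)$. The potential enters the equation of motion only through the constants $c_0$ and $t_0$ given by
\begin{equation}\label{constants}
c_0^{-1}=\int_\R(\phi_0')^2\ud x,\qquad \ln r_0=\iint_{\R^2}\ln|x-x'|\,\phi_0'(x)\phi_0'(x')\ud x\ud x',\qquad t_0=\frac{r_0}{2\sqrt e}.
\end{equation}
For $W'(u)=\frac1{2\pi}\sin2\pi u$ one has $\phi=\frac12+\frac1\pi\arctan\frac x{y+1}$ and $t_0=e^{-1/2}$. Throughout,
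$$L:=|\ln\eps|,\qquad h:=\eps^{1/4},\qquad \gamma(v):=(1-v^2)^{-1/2}.$$

To allow both orientations, put $\phi^{+1}=\phi$ and $\phi^{-1}(x,y)=1-\phi(-x,y)$. Given $b_i\in\{\pm1\}$, $z_1^0<\dots<z_N^0$ and $|v_i^0|<1$, let
$$u^0_\eps(x,y,t):=\sum_{i=1}^Nb_i\,\phi^{b_i}\Big(\gamma(v_i^0)\frac{x-z_i^0-v_i^0t}\eps,\frac y\eps\Big).$$
Each summand solves \eqref{maineq} with $\eta=\sigma=0$. Our initial condition is
\begin{equation}\label{initial}
(\ue,\pt_t\ue)=(u_\eps^0,\pt_tu^0_\eps)+(w^0,w^1)\ \text{ at }t=0,\qquad \|w^0\|_\eps+\|w^1\|_{L^2}\le h,
\end{equation}
where $(w^0,w^1)\in H^1(\R^2_+)\times L^2(\R^2_+)$ and
$$\|w\|_\eps^2:=\int_{\R^2_+}|\nabla w|^2+\frac1\eps\int_\Gamma w^2.$$
The initial datum of \cite{GP} is the case $b_i=1$, $v_i^0=0$, $w^0=0$.

A \emph{path} is a function $z:(-\infty,T]\to\R$ whose velocity $v=\dot z$ is Lipschitz, constant for $t\le0$, and less than $1$ in modulus. We write
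$$\gamma=\gamma(v),\qquad\beta=\operatorname{artanh}v,\qquad\kappa=\frac{\ud}{\ud t}(\gamma v)=\gamma\dot\beta.$$
The coordinates of an event $(x,t)$ in the rest frame of the path at time $s$, and its Lorentzian distance from $(z(s),s)$, are
$$\tau(s)=\gamma(s)\big[t-s-v(s)(x-z(s))\big],\quad \xi(s)=\gamma(s)\big[x-z(s)-v(s)(t-s)\big],\quad\varrho(s)=\sqrt{\tau^2-\xi^2}.$$
Let $s_*$ be the retarded time, defined by $t-s_*=|x-z(s_*)|$. We define the \emph{retarded stress} at $x\ne z(t)$ and, for $\ell>0$, the \emph{self-force} by
\begin{align}
S[z](x,t)&:=-\frac1{\pi\xi(s_*)}+\frac1\pi\int_{-\infty}^{s_*}\frac{\dot\beta(s)}{\tau(s)+\varrho(s)}\ud s,\label{Sdef}\\
F_\ell[z](t)&:=\frac{\kappa(t)}{2\pi}\ln\frac{\ell}{\gamma(t)t_0\eps}+\frac1\pi\int_{-\infty}^{t-\ell}\frac{\dot\beta(s)}{\tau(s)+\varrho(s)}\bigg|_{x=z(t)}\ud s.\label{Fdef}
\end{align}
The equation of motion is the following system for $N$ paths:
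\begin{equation}\label{EoM}
\begin{cases}
\displaystyle F_h[z_i](t)+\frac\eta{c_0}\gamma_iv_i=-b_i\Big(\sigma(z_i(t),t)+\sum_{j\ne i}b_jS[z_j](z_i(t),t)\Big),& t>0,\\
z_i(t)=z_i^0+v_i^0t,&t\le0.
\end{cases}
\end{equation}
It gives $\ddot z_i(t)$ in terms of the present position and velocity and of a strictly earlier history. So it has a unique solution, found by the method of steps, until two paths meet or a Lorentz factor reaches $h/(t_0\eps)$.

The parameters $T,\eta,\sigma$ and the initial data may depend on $\eps$. For a fixed $M\ge2$ we assume that $\sigma$ is smooth and vanishes for $|x|\ge ML$, and that
\begin{equation}\label{A1}
\frac1M\le T\le M\sqrt L,\qquad 0\le\eta\le MT,\qquad|\sigma|+|\pt_x\sigma|+|\pt_t\sigma|\le\frac{ML}{T^2},\qquad |z_i^0|\le M.
\end{equation}
This covers stresses of order $L$ on times of order $1$, which change the velocities by order $1$. It also covers stresses of order $1$ on times of order $\sqrt L$, on which the interactions move the dislocations by order $1$. We consider motions that stay separated and subsonic:
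\begin{equation}\label{A2}
|z_i-z_j|\ge\frac1M\quad(i\ne j),\qquad|v_i|\le v_*:=\min\Big\{1-\frac1M,\frac MT\Big\}.
\end{equation}

\begin{thm}\label{mainthm}
Assume \eqref{eq:W}. There exist $C,\eps_0>0$, depending only on $W,N,M$, with the following property. Let $0<\eps<\eps_0$, assume \eqref{A1}, and suppose that the solution of \eqref{EoM} exists and satisfies \eqref{A2} on $[0,T]$. Let $\ue$ solve \eqref{maineq} and \eqref{initial}, and put $\delta_\eps=\eps^{1/4}e^{C\sqrt{|\ln\eps|}}$. Then there are Lipschitz curves $x_1,\dots,x_N$ such that:
\begin{itemize}
\item[i)] For every $t\in[0,T]$,
$$\Big\|\ue(\cdot,0,t)-\sum_{i=1}^Nb_i\phi^{b_i}\Big(\gamma_i(t)\frac{\cdot-x_i(t)}\eps,0\Big)\Big\|_{L^2(\R)}\le\sqrt\eps\,\delta_\eps.$$
\item[ii)] For every $i$, \ $\|x_i-z_i\|_{W^{1,\infty}(0,T)}\le\delta_\eps$.
\end{itemize}
\end{thm}

Statement (i) determines the centers $x_i$ to a small fraction of the core width. The proof also describes $\ue$ in the whole half-plane, with error $\delta_\eps$ in the energy norm; see \eqref{final}. Three consequences are as follows.

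\begin{cor}\label{maincor}
Let $T$, $\eta$, $z_i^0$, $v_i^0$ and a smooth function $\sigma_0(x,t)$ with compact support be independent of $\eps$. In each of the following cases Theorem \ref{mainthm} applies for small $\eps$, in case (ii) after a change of the unit of time.
\begin{itemize}
\item[i)] (Frank's law.) Let $\sigma=\frac L{2\pi}\sigma_0$. Suppose that the solutions of
$$\frac{\ud}{\ud t}\frac{\dot z_i^*}{\sqrt{1-(\dot z_i^*)^2}}=-b_i\sigma_0(z_i^*,t),\qquad z_i^*(0)=z_i^0,\quad\dot z_i^*(0)=v_i^0,$$
do not meet on $[0,T]$. Then $\|x_i-z_i^*\|_{W^{1,\infty}}\le C/L$.
\item[ii)] (Newton's law.) Replace the bulk equation by $\frac{2\pi m_0}L\pt_t^2\ue=\Delta\ue$, with $m_0>0$. Let $\sigma=\sigma_0$, $v_i^0=0$ and $w^0=w^1=0$. Suppose that the solution of
$$m_0\ddot z_i^*+\frac\eta{c_0}\dot z_i^*=\frac1\pi\sum_{j\ne i}\frac{b_ib_j}{z_i^*-z_j^*}-b_i\sigma_0(z_i^*,t),\qquad z_i^*(0)=z_i^0,\quad\dot z_i^*(0)=0,$$
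has no collision on $[0,T]$. Then $\|x_i-z_i^*\|_{W^{1,\infty}}\le C/\sqrt L$.
\item[iii)] (Sudden loading.) Let $N=b_1=1$ and $\eta=v_1^0=0$, and let $\sigma=\sigma_0$ equal a constant $-\bar\sigma$ near $\{z_1^0\}\times[0,T]$. With $L_0=-\ln(t_0\eps)$,
$$\dot x_1(t)=2\pi\bar\sigma\Big(\frac t{L_0}+\frac{t-t\ln t}{L_0^2}\Big)+O(L^{-3})\qquad\text{for a.e. }t\in(0,T).$$
\end{itemize}
\end{cor}

Setting $m_0=0$, $\eta=b_i=1$ and $\sigma_0=0$ in the equation of (ii) gives \eqref{overdamped}. The term $t\ln t$ in (iii) is due to the memory, and no choice of a constant mass produces it.

For smooth paths the limit $F_0:=\lim_{\ell\to0}F_\ell$ exists. Its linearization at rest is multiplication of the Laplace transform of $\ddot z$ by $-\frac1{2\pi}\ln(e^{\gamma_E}t_0\eps s)$, where $\gamma_E$ is Euler's constant. For the sinusoidal potential this is the low-frequency form of Eshelby's mass, including the additive constant; compare \cite[(6a)]{PDP}. The symbol vanishes at some $s\sim1/\eps$, which is a runaway mode like that of the Lorentz--Dirac equation. This is why we keep $\ell=h$ in \eqref{EoM}.

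We do not claim that the exponent $1/4$ is optimal. Collisions, sonic speeds and edge dislocations are not treated.

\subsection{Heuristics}
Following Eshelby, we prescribe a rigid core on $\Gamma$, here with its Lorentz contraction, and solve the wave equation exactly with these boundary values. The sum $\cU$ of $N$ such waves violates the boundary condition by a residual $\cR$ which is \emph{not} small. Equation \eqref{EoM} says only that $\cR$ is almost orthogonal to the $N$ translation modes. In \cite{GM,GP} the rest of the residual is removed by correctors. We need none, because the energy controls $\eps^{-1}\int_\Gamma w^2$, where $w=\ue-\cU$, so that $\int_\Gamma\cR w$ gains a factor $\sqrt\eps$.

The main difficulty is stability. The time interval is at least of order $1/\eps$ in core units, the cores accelerate, and the error in their positions may be much larger than their width. We use a relative energy \cite{Daf} corrected by a localized momentum, and we modulate the positions, as in the stability theory of solitons \cite{Wei,Stu,MMT}. We translate each radiated wave as a whole, and we do not modulate the velocities. With this choice all terms of order $1/\eps$ cancel in the derivative of the energy. The remaining growth rate is the energy norm of the derivative of $\cU$ along the motion, and its time integral is $O(\sqrt L)$. Gronwall's lemma therefore loses only a factor $e^{C\sqrt L}=\eps^{-o(1)}$.

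\subsection{Notations}
Constants $c,C>0$, and those implied by $O(\cdot)$, depend only on $W,N,M$, and $\eps$ is small in terms of these. We write $\R^2_+=\R\times(0,\infty)$ and $\jb x=(1+x^2)^{1/2}$, and $H$ is the Heaviside function. The norms of $L^2(\R^2_+)$ and $L^2(\Gamma)$ are $\|\cdot\|$ and $\|\cdot\|_\Gamma$. In Section \ref{sec4}, integrals with no domain are over $\R^2_+$. We put
$$\lambda:=\sqrt L/T\ge1/M.$$

\subsection{Organization of the paper}
Section \ref{sec2} treats the layer, the Cauchy problem, the retarded stress and the system \eqref{EoM}. The approximate solution is built in Section \ref{sec3}. Section \ref{sec4} contains the stability argument and the proofs of Theorem \ref{mainthm} and Corollary \ref{maincor}.

\section{Preliminary results}\label{sec2}

\subsection{The layer solution $\phi$}
We use two published estimates, \cite[Theorem 1.6]{CS} and \cite[Theorem 3.1]{GM}:
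\begin{equation}\label{known}
0<\phi_0'(x)\le C\jb x^{-2},\qquad\Big|\phi_0(x)-H(x)+\frac1{\alpha\pi x}\Big|\le\frac C{x^2}\quad\text{for }|x|\ge1.
\end{equation}
The next lemma holds equally for $\phi^{-1}$, which has the same constants \eqref{constants}.

\begin{lem}\label{lem:phi}
For each $j\ge1$, with constants depending on $j$,
\begin{equation}\label{phidecay}
|\phi_0^{(j)}(x)|\le C\jb x^{-1-j},\quad|\nabla^j\phi(x,y)|\le\frac C{(1+|x|+y)^j},\quad\pt_y\phi(x,0)=-\frac1{\pi x}+O(x^{-2}).
\end{equation}
The Fourier transform $m(k)=\int e^{-ikx}\phi_0'\ud x$ satisfies
\begin{equation}\label{mbounds}
|m|\le C\jb k^{-2},\qquad|m-1|\le C|k|^{3/4},\qquad|(k\pt_k)^jm|\le C|k|^{3/4}\jb k^{-4}.
\end{equation}
\end{lem}

\begin{proof}
All derivatives of $\phi$ are bounded, by elliptic regularity. The Green function of $(-\pt_x^2)^{1/2}+\alpha$ is $\mathcal G(x)=\frac1\pi\int_0^\infty e^{-\alpha y}\frac y{x^2+y^2}\ud y$. It is integrable, and $|\mathcal G^{(j)}(x)|\le C|x|^{-2-j}$. Differentiating the boundary condition gives $\phi_0'=\mathcal G*q$ with $q=(\alpha-W''(\phi_0))\phi_0'$.

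Suppose that the first bound in \eqref{phidecay} holds up to order $j$. Then $q^{(i)}=O(\jb x^{-3-i})$ for $i<j$, and $q^{(j)}=O(\jb x^{-1})\phi_0^{(j+1)}+O(\jb x^{-3-j})$. For $|x|\ge1$, split $q$ with a cutoff adapted to $\{|x'-x|<|x|/2\}$. Put $j$ derivatives on the near part of $q$, and on $\mathcal G$ for the far part. This gives
$$|\phi_0^{(j+1)}(x)|\le C|x|^{-2-j}+C|x|^{-1}\sup_{|x'|\ge|x|/2}|\phi_0^{(j+1)}(x')|.$$
Iterating $j+2$ times proves the bound at order $j+1$.

The second bound follows from rescaled Schauder estimates for the Dirichlet problem, and the third from \eqref{layer} and \eqref{known}. Finally, $\phi_0'$ has mass $1$ and a finite moment of order $3/4$. The function $(k\pt_k)^jm$ is the transform of $(-\pt_x\circ x)^j\phi_0'$, which has mean zero, is $O(\jb x^{-2})$, and has integrable derivatives of all orders. This gives \eqref{mbounds}.
\end{proof}

Fix a nonzero $\zeta\in C_c^\infty(\R^2_+)$ with $\zeta\ge0$. Given points $x_i$, put $\zeta_i=\eps^{-2}\zeta(\frac{x-x_i}\eps,\frac y\eps)$. By scaling and the Poincar\'e and Sobolev inequalities,
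\begin{equation}\label{scaled}
\Big|\int_{\R^2_+}w\zeta_i\Big|\le C\|w\|_\eps,\qquad\frac1\eps\int_\Gamma|w|^3\le C\|w\|_\eps^3.
\end{equation}

\begin{lem}\label{lem:coercive}
Let $|x_i-x_j|\ge\frac1{2M}$ for $i\neq j$. Let $V=V(x)$ satisfy $|V|\le1-\frac1M$ and equal a constant $v_i$ on $\{|x-x_i|\le\frac1{8M}\}$. Put $f=\sum_ib_i\phi^{b_i}(\gamma(v_i)(x-x_i)/\eps,0)$. Then, whenever $\|w\|_\eps<\infty$,
$$\int_{\R^2_+}\big((1-V^2)w_x^2+w_y^2\big)+\frac1\eps\int_\Gamma W''(f)w^2\ge c\|w\|_\eps^2-C\sum_i\Big(\int_{\R^2_+}w\zeta_i\Big)^2.$$
\end{lem}

\begin{proof}
The function $\phi_x$ is a positive solution of the linearized problem. Hence
$$\int_{\R^2_+}|\nabla w|^2+\int_\Gamma W''(\phi)w^2\ge\int_{\R^2_+}\phi_x^2\,|\nabla(w/\phi_x)|^2,$$
with equality for compactly supported $w$, and in general by density and Fatou's lemma. So the form of a single layer is nonnegative and vanishes only on multiples of $\phi_x$. The same holds after a reflection or a dilation in $x$.

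If the lemma fails, there are $\eps_n\to0$ and $w_n$ with $\|w_n\|_{\eps_n}=1$ and $\int w_n\zeta_i\to0$, for which the left-hand side is at most $o(1)$. We may assume that the $v_i$ converge. Rescale by $\eps_n$ around $x_i$ and take a weak limit $w^i$ in $H^1_{loc}$; the traces converge in $L^2_{loc}$. For large $K$ we have $W''(f)\ge\alpha/2$ outside the intervals $|x-x_i|\le K\eps_n$. By lower semicontinuity, the sum of the single-layer forms of the $w^i$ is at most $0$. So each $w^i$ is a multiple of a positive function, and $\int w^i\zeta=0$ forces $w^i=0$. Thus $\eps_n^{-1}\int_{|x-x_i|\le K\eps_n}w_n^2\to0$, and the left-hand side is at least $c-o(1)$. This is a contradiction.
\end{proof}

\subsection{The Cauchy problem}
By a solution we mean a weak solution with $\pt_t^j(\ue-u_\eps^0)\in L^\infty(0,T;H^{1-j})$ for $j=0,1$. We call it \emph{strong} if $\pt_t^j(\ue-u^0_\eps)\in L^\infty(0,T;H^{2-j})$ for $j=0,1,2$.

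\begin{lem}\label{lem:cauchy}
Problem \eqref{maineq}, \eqref{initial} has a unique solution. It is a weak-$*$ limit of strong solutions whose data converge in $H^1\times L^2$.
\end{lem}

\begin{proof}
Here $\eps$ is fixed, and constants may depend on $\eps$ and $\sigma$. The function $\psi=\ue-u^0_\eps$ solves the wave equation with $\eta\eps\psi_t-\psi_y+J(x,t,\psi)=0$ on $\Gamma$. The function $J$ has bounded derivatives, and $J$ and its $(x,t)$-derivatives are $O(|\psi|+\jb x^{-1})$. The energy estimate and Galerkin's method give existence.

For smooth data that satisfy the boundary condition, apply the energy estimate also to $\psi_t$. The only superquadratic term is $\int_\Gamma J_{\psi\psi}\psi_t^3$, and
$$\int_\Gamma|\psi_t|^3\le C\|\psi_t\|\,\|\psi_t\|_{H^1}^2.$$
So Gronwall's lemma and elliptic regularity give a strong solution. Such data are dense, since a term $y\chi(ny)q(x)$, with $\chi$ a cutoff, changes the normal derivative without changing the trace and tends to $0$ in $H^1$. Weak-$*$ limits of solutions are solutions, by local compactness of the traces.

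For the linear problem with zero data, the map from the boundary source to the trace has Laplace--Fourier symbol $(\eta\eps s+\sqrt{s^2+k^2})^{-1}$, of modulus at most $1/\operatorname{Re}s$. Since $J$ is Lipschitz in $\psi$, taking $\operatorname{Re}s$ large shows that two solutions have the same trace. Hence they coincide.
\end{proof}

\subsection{The retarded stress $S$}
Suppose that boundary values on $\Gamma$ form a subsonic traveling wave for $t\le0$. Their \emph{causal extension} is the solution of the wave equation with these boundary values that equals the corresponding bounded traveling wave for $t\le0$. Discontinuous data are understood after convolution in $x$ with a test function. Formulas for the field of a nonuniformly moving dislocation are classical \cite{Mar}; we derive the form that we need.

\begin{lem}\label{lem:S}
Let $z$ be a path with $|v|\le1-\frac1M$, let $n=\sup|\dot\beta|$, and let $0\le t\le T$.
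\begin{itemize}
\item[i)] For $|x-z(t)|\ge\frac1{8M}$ we have $|S[z]|\le C(1+n\ln(2+T))$ and $|\nabla_{x,t}S[z]|\le C(1+n)$.
\item[ii)] If $z$ is smooth and $U^0$ is the causal extension of $H(x-z(t))$, then $\pt_yU^0(x,0,t)=S[z](x,t)$ for $x\ne z(t)$.
\item[iii)] If $z$ is smooth, then, with all functions of the path evaluated at $t$,
$$\lim_{x\to z}\Big[S[z]+\frac1{\pi\gamma(x-z)}+\frac\kappa{2\pi}\ln|x-z|\Big]=F_0[z]+\frac\kappa{2\pi}\Big(\ln\frac{r_0\eps}\gamma-v^2\Big).$$
\end{itemize}
\end{lem}

\begin{proof}
Differentiation in $s$ gives
\begin{equation}\label{frame}
\xi'=-\tau\dot\beta,\qquad\tau'=-\gamma^{-1}-\xi\dot\beta,\qquad\varrho\varrho'=-\tau/\gamma.
\end{equation}

(i) The time $s_*$ is a Lipschitz function of $(x,t)$. Both $t-s_*$ and $|\xi(s_*)|=\tau(s_*)$ are comparable to $|x-z(t)|$. For $s<s_*$,
\begin{equation}\label{geom}
c(t-s)\le\tau\le C(t-s),\qquad\varrho^2\ge c(t-s)(s_*-s),\qquad|\nabla_{x,t}\varrho|\le C(t-s)/\varrho.
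\end{equation}
The first bound follows. The gradient of the integrand in \eqref{Sdef} is at most $Cn(t-s)^{-3/2}(s_*-s)^{-1/2}$, which gives the second.

(ii) Put $x_\pm=t\pm x$. For data that vanish in the past, the Dirichlet-to-Neumann map has symbol $-\sqrt{s+ik}\sqrt{s-ik}$. So it equals $-2\pt_+^{1/2}\pt_-^{1/2}$, where $\pt_\pm^{1/2}$ are the causal half-derivatives in $x_\pm$. On traveling waves this operator has symbol $-|k|/\gamma$, so the formula applies to them too.

Write the path as $x_+=P(x_-)$, with $P$ increasing. Then
$$\pt_+^{1/2}H(x-z(t))=\pi^{-1/2}(x_+-P(x_-))_+^{-1/2}.$$
Let $x>z(t)$; the other case follows by reflection. Applying $\pt_-^{1/2}$, we find
$$\pt_yU^0=-\frac1\pi\int_{-\infty}^{x_-}\frac{P'(r)\ud r}{(x_+-P(r))^{3/2}(x_--r)^{1/2}}=-\frac1\pi\int_{-\infty}^{s_*}\frac{\ud s}{\gamma\,\theta_+^3\theta_-},\qquad\theta_\pm:=\sqrt{\tau\pm\xi}.$$
By \eqref{frame} and the identity $(\theta_++\theta_-)^2=2(\tau+\varrho)$,
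$$\frac{\ud}{\ud s}\,\frac2{\theta_+(\theta_++\theta_-)}=\frac1{\gamma\,\theta_+^3\theta_-}+\frac{\dot\beta}{\tau+\varrho}.$$
The differentiated function vanishes at $-\infty$ and equals $1/\xi(s_*)$ at $s_*$. This proves (ii).

(iii) Put $x'=x-z(t)$ and $\xi_*=\xi(s_*)$. We have $\xi(t)=\gamma x'$, $\tau(t)=-\gamma vx'$ and $\tau(s_*)=|\xi_*|$. By \eqref{frame},
$$\xi_*-\gamma x'=\int_{s_*}^t\tau\dot\beta\ud s=\frac\kappa2\gamma^2x'^2(1-v^2)+o(x'^2),\qquad\text{so}\qquad\frac1{\pi\gamma x'}-\frac1{\pi\xi_*}\to\frac\kappa{2\pi}(1-v^2).$$
On $[t-\ell,s_*]$ use $\varrho$ as the variable. With constants depending on the path, we have $\dot\beta\ud s=-\kappa(s)\varrho\ud\varrho/\tau$, $\kappa(s)=\kappa+O(\tau)$ and $\tau=(\varrho^2+\xi_*^2)^{1/2}(1+O(\tau))$. The substitution $\varrho=|\xi_*|\sinh r$ turns the main term into $\kappa\int e^{-r}\sinh r\ud r$. Hence, as $x'\to0$,
$$\int_{t-\ell}^{s_*}\frac{\dot\beta\ud s}{\tau+\varrho}=\kappa\Big(\frac12\ln\frac{2\ell}{\gamma^2|x'|}-\frac14\Big)+O(\ell)+o(1).$$
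The expression in (iii) is therefore $F_\ell[z]+\frac\kappa{2\pi}\big(\frac12-v^2+\ln\frac{2t_0\eps}\gamma\big)+O(\ell)+o(1)$. Let $x'\to0$ and then $\ell\to0$, and use $r_0=2\sqrt e\,t_0$.
\end{proof}

\subsection{Preliminary results on the delay system}
At $x=z(t)$ we can write
$$\frac2{\tau(s)+\varrho(s)}=\frac{K(t,s)}{t-s},\qquad K=\frac2{\gamma(s)(1-v(s)\tilde v)+\sqrt{1-\tilde v^2}},\qquad\tilde v=\frac{z(t)-z(s)}{t-s}.$$
If $|v|\le1-\frac1M$ and $|\dot\beta|\le n$, then
\begin{equation}\label{Kbounds}
|K(t,s)-\gamma(t)|\le C\min\{1,n(t-s)\},\qquad|(\pt_t+\pt_s)K|\le Cn.
\end{equation}
In particular $F_0$ exists for smooth paths, and
\begin{equation}\label{F0Fh}
F_0[z](t)-F_h[z](t)=\frac1{2\pi}\int_0^h\big(K(t,t-r)\dot\beta(t-r)-\gamma(t)\dot\beta(t)\big)\frac{\ud r}r.
\end{equation}

\begin{lem}\label{lem:ode}
Assume \eqref{A1}, and let the solution of \eqref{EoM} satisfy \eqref{A2} on $[0,T_1]$, where $T_1\le T$. Then, on $(0,T_1)$,
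$$|\dot\beta_i|\le\frac CL(1+\sup|\sigma|)\le\frac C{T^2},\qquad\|\ddot\beta_i\|_{L^1}\le\frac CT,\qquad\Big\|F_h[z_i]-\frac L{2\pi}\kappa_i\Big\|_{L^1}\le C.$$
\end{lem}

\begin{proof}
We drop the index $i$, and recall that $\dot\beta=0$ at negative times. The equation reads
\begin{equation}\label{volterra}
\gamma\dot\beta(t)\ln\frac h{\gamma t_0\eps}+\int_{-\infty}^{t-h}\frac{K(t,s)}{t-s}\dot\beta(s)\ud s=E(t),
\end{equation}
where $E$ collects the friction and the stresses. The logarithm is $\frac34L+O(1)$.

Let $n$ be the supremum of all $|\dot\beta_j|$ up to time $t$. As long as $n\le L$, \eqref{Kbounds} gives
\begin{equation}\label{quarter}
\int_0^{(t-h)_+}\frac{K(t,s)}{\gamma(t)(t-s)}\ud s\le\frac L4+C\ln L.
\end{equation}
Since $\eta v_*\le M^2$, Lemma \ref{lem:S}(i) gives $|E|\le C(1+\sup|\sigma|+n\ln L)$. Hence $n\le CL^{-1}(1+\sup|\sigma|)$. The same bound holds at $t=0^+$, so by continuity it holds up to $T_1$.

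Now $E$ is Lipschitz, with $|\dot E|\le CL/T^2$. By \eqref{volterra}, $\dot\beta$ is Lipschitz on $(0,T_1)$. Differentiate \eqref{volterra} after the substitution $s=t-r$, divide by $\gamma(t)$, and integrate in $t$. The bound \eqref{quarter} also holds for the integral in $t\in(s+h,T_1)$ at fixed $s$. Using \eqref{Kbounds}, we obtain
$$\Big(\frac34L-C\Big)\|\ddot\beta\|_{L^1}\le\Big(\frac L4+C\ln L\Big)\big(\|\ddot\beta\|_{L^1}+|\dot\beta(0^+)|\big)+Cn^2LT+\frac{CL}T.$$
This is the second estimate. Finally, \eqref{Kbounds} gives
$$2\pi F_h[z]=\kappa\ln\frac T{\gamma t_0\eps}+\gamma\int_h^T\big(\dot\beta(t-r)-\dot\beta(t)\big)\frac{\ud r}r+O(n^2T).$$
The total variation of $\dot\beta$, including its jump at $0$, is at most $C/T$. So the integral has $L^1$ norm at most $C$. Together with $\|\kappa\|_{L^1}\le C/T$, this gives the third estimate.
\end{proof}

Because the accelerations jump at $t=0$, we smooth the paths. Take $0\le\vartheta\in C_c^\infty(0,1)$ with integral $1$, and put
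$$\bar v_i(t)=\int v_i(t-hr)\vartheta(r)\ud r,\qquad\bar z_i(t)=z_i^0+\int_0^t\bar v_i.$$
Then $\bar z_i=z_i$ for $t\le0$.

\begin{lem}\label{lem:smooth}
Under the assumptions of Theorem \ref{mainthm}, we have $|\bar z_i-z_i|+|\bar v_i-v_i|\le Ch$ on $[0,T]$. Each $v=\bar v_i$ satisfies
\begin{equation}\label{vbounds}
|v|\le v_*,\quad|\dot v|\le\frac C{T^2},\quad\|\ddot v\|_{L^1}\le\frac CT,\quad\|\pt_t^{j+1}v\|_{L^\infty}+\|\pt_t^{j+2}v\|_{L^1}\le\frac C{h^j}\quad(j=1,2).
\end{equation}
Moreover, $\|d_i\|_{L^1(0,T)}\le hL^C$, where
\begin{equation}\label{defect}
d_i(t):=F_0[\bar z_i]+\frac\eta{c_0}\bar\gamma_i\bar v_i+b_i\Big(\sigma(\bar z_i,t)+\sum_{j\ne i}b_jS[\bar z_j](\bar z_i,t)\Big).
\end{equation}
\end{lem}

\begin{proof}
Lemma \ref{lem:ode} gives the bounds on $\bar z_i$ and $\bar v_i$, and also $\|\dot{\bar\beta}_i-\dot\beta_i\|_{L^1}\le Ch$. By \eqref{F0Fh}, $\|F_0[\bar z_i]-F_h[\bar z_i]\|_{L^1}\le Ch$. The kernels $K$ of $\bar z_i$ and $z_i$ differ by $O(h)$, so $\|F_h[\bar z_i]-F_h[z_i]\|_{L^1}\le hL^C$.

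The retarded times in $S[\bar z_j](\bar z_i,t)$ and $S[z_j](z_i,t)$ differ by $O(h)$. Before both of them, the two values of $\tau$ differ by $O(h(t-s))$, and so do the two values of $\varrho^2$. Thus the values of $\varrho$ differ by $O(h(t-s)/\varrho)$. By \eqref{geom}, the two stresses differ by at most $hL^C$. The remaining terms are Lipschitz in the position and velocity, with constants at most $CL$. Subtracting \eqref{EoM} from \eqref{defect} completes the proof.
\end{proof}

\section{Construction of the approximate solution}\label{sec3}

From here to the last step of the proof of Theorem \ref{mainthm} we use only the smoothed paths, and we omit the bars.

\subsection{The wave radiated by one core}
Let $z$ be a smooth path satisfying \eqref{vbounds}, and let $\phi$ stand for either of $\phi^{\pm1}$. Put
$$\Phi=\phi\Big(\gamma(t)\frac{x-z(t)}\eps,\frac y\eps\Big),\qquad f=\Phi|_\Gamma,\qquad X_0=\pt_t+v(t)\pt_x.$$
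Let $U$ be the causal extension of $f$. It differs from the initial traveling wave by a function that is smooth in $t$ with values in every $H^j(\R^2_+)$. Define
$$G=U-\Phi,\qquad Q=\pt_yG|_\Gamma.$$
Thus $G=0$ on $\Gamma$, and $Q\in L^2(\Gamma)$ is the additional stress caused by acceleration.

\begin{prop}\label{prop:core}
For every $t\in[0,T]$:
\begin{itemize}
\item[i)] $\|\nabla G_x\|+\|X_0U_x\|+\|X_0U_t\|\le C\lambda$;
\item[ii)] $\|Q\|_\Gamma+\|X_0Q\|_\Gamma+\|\min\{1,|x-z|\}Q_x\|_\Gamma\le C/h$;
\item[iii)] $|\pt_yU(x,0,t)-S[z](x,t)|\le C\sqrt\eps$ for $|x-z(t)|\ge\frac1{8M}$;
\item[iv)] $\big|\int_\Gamma Qf_x\ud x-F_0[z](t)\big|\le C\sqrt\eps$.
\end{itemize}
\end{prop}

\begin{proof}
The proof uses integration by parts in time on the Fourier side, as is usual for subsonic sources; compare \cite{KKS}.

\medskip
\noindent{\em Step 1: a formula for $U$.}
A hat denotes the Fourier transform in the variable $x-z(t)$, with dual variable $k$. A tilde denotes this transform followed by $\int_0^\infty\sin(ly)\,\cdot\ud y$, $l>0$. Then $X_0$ becomes $\pt_t$, and $\pt_t$ becomes $\pt_t-ikv$. Put
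$$\omega=\sqrt{k^2+l^2},\qquad\Omega^\pm=\omega\mp kv,\qquad g=\widehat{f_x}=m(\eps k/\gamma).$$
Note that $c\omega\le\Omega^\pm\le2\omega$ and $\Omega^+\Omega^-=l^2+k^2/\gamma^2$. The wave equation becomes $((\pt_t-ikv)^2+\omega^2)\widetilde{U_x}=lg$. Let $A^\pm$ solve
$$\mp i\dot A^\pm+\Omega^\pm A^\pm=g,\qquad A^\pm=g/\Omega^\pm\ \text{ for }t\le0.$$
Since $(\pt_t-ikv)A^\pm=\pm i(g-\omega A^\pm)$, we have
\begin{equation}\label{halfwaves}
\widetilde{U_x}=\frac l{2\omega}(A^++A^-),\quad\widetilde{U_{xt}}=-\frac{il}2(A^+-A^-),\quad\widetilde{\Phi_x}=\frac l{2\omega}\Big(\frac g{\Omega^+}+\frac g{\Omega^-}\Big).
\end{equation}

\medskip
\noindent{\em Step 2: expansion of $A^\pm$.}
Omitting the superscripts, define
$$B_0=g/\Omega,\qquad B_{j+1}=\pm i\dot B_j/\Omega,\qquad D_0=A,\qquad D_{j+1}=D_j-B_j.$$
Then $\dot D_j=\mp i\Omega D_{j+1}$. For $j\ge1$, both $B_j$ and $D_j$ vanish for $t\le0$, and $\mp i\dot D_j+\Omega D_j=\pm i\dot B_{j-1}$. As $\Omega$ is real,
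$$|D_j|\le\int_0^T|\dot B_{j-1}|\ud t,\qquad|D_j|\le|B_j|+|D_{j+1}|\le2\int_0^T|\dot B_j|\ud t.$$
Regard $g$ as a function of $v$ and $k$. By \eqref{mbounds},
\begin{equation}\label{gbounds}
|g|\le Cn_0,\qquad|\pt_v^jg|\le Cn_1\quad(1\le j\le4),\qquad n_1\le Cn_0,
\end{equation}
with $n_0=\jb{\eps k}^{-2}$ and $n_1=|\eps k|^{3/4}\jb{\eps k}^{-4}$. Put $\fm=n_0/\omega+n_1/|k|$. Then $|\pt_v^jB_0|\le C|k|\fm/\omega$ for $1\le j\le4$. By \eqref{vbounds},
$$\int_0^T|\dot B_j|\ud t\le C\nu_j\frac{|k|\fm}{\omega^{1+j}},\qquad(\nu_0,\nu_1,\nu_2,\nu_3)=(1,T^{-1},h^{-1},h^{-2}).$$
Consequently
\begin{equation}\label{Dbounds}
|D_1|\le C\frac{|k|\fm}\omega\min\Big\{1,\frac1{T\omega}\Big\},\quad|D_2|\le C\frac{|k|\fm}{h\omega^3},\quad|D_3|\le C\frac{|k|\fm}{h\omega^3}\min\Big\{1,\frac1{h\omega}\Big\}.
\end{equation}
We also have $B_1^\pm=\pm i\dot g(\Omega^\pm)^{-2}+ik\dot vg(\Omega^\pm)^{-3}$. The first terms nearly cancel when the two signs are added, so
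\begin{equation}\label{cancel}
|B_1^++B_1^-|+h|\dot B_1^++\dot B_1^-|\le\frac{Cn_0|k|}{\omega^3},\qquad|\Omega^+B_1^++\Omega^-B_1^-|\le\frac{Cn_0|k|}{T\omega^2}.
\end{equation}

\medskip
\noindent{\em Step 3: proof of (i).}
By \eqref{halfwaves}, $\widetilde{G_x}=\frac l{2\omega}(D_1^++D_1^-)$. Both $\omega\widetilde{G_x}$ and $\widetilde{X_0U_x}$ are bounded by
$$C\omega(|D_1^+|+|D_1^-|)\le Cn_0\min\{1,1/(T\omega)\}.$$
Moreover,
$$\iint_{\omega\ge1}\frac{n_0^2}{\omega^2}\ud k\ud l\le CL,\qquad\int\frac{n_1^2}{k^2}\ud k\le C\eps.$$
Plancherel's theorem now bounds the first two norms in (i) by $C(1+\sqrt L/T)\le C\lambda$. For the third,
$$\widetilde{X_0U_t}=\frac{il}{2k}(\Omega^+D_1^++\Omega^-D_1^-).$$
For $\omega\le1/\eps$ we bound this by $C\fm\min\{\omega,1/T\}$. For $\omega\ge1/\eps$ we write $D_1=B_1+D_2$ and use \eqref{cancel}, which gives the bound $Cn_0/(T\omega)+C\fm/(h\omega)$. The $L^2$ norm is again at most $C\lambda$.

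\medskip
\noindent{\em Step 4: proof of (ii).}
Inverting the sine transform gives
\begin{equation}\label{Qformula}
\widehat Q=\frac1{i\pi k}\int_0^\infty\frac{l^2}\omega(D_1^++D_1^-)\ud l.
\end{equation}
We compute the contribution of $B_1$ from
$$\frac1{\pi k}\int_0^\infty\frac{l^2}\omega\big((\Omega^+)^{-2}-(\Omega^-)^{-2}\big)\ud l=\frac{4v}\pi\int_0^\infty\frac{l^2\ud l}{(l^2+k^2/\gamma^2)^2}=\frac{\gamma v}{|k|}$$
and the derivative of this identity in $v$. The contribution is $(\frac\kappa2g+\gamma v\dot g)/|k|$. Let $\chi$ be smooth and even, with $\chi=0$ for $|k|\le1$ and $\chi=1$ for $|k|\ge2$. Split $Q=Q_1+Q_2$, where
$$\widehat{Q_1}=\frac{\chi(k)}{|k|}\Big(\frac\kappa2g+\gamma v\dot g\Big).$$
For $|k|\ge2$, $\widehat{Q_2}$ is given by \eqref{Qformula} with $D_2$ in place of $D_1$. For $|k|\le2$, use $|D_1|+|\dot D_1|\le C|k|\fm/\omega$ where $l\le1$, and use $D_1=B_1+D_2$ and \eqref{cancel} where $l\ge1$. By \eqref{Dbounds},
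\begin{equation}\label{Q2}
|\widehat{Q_2}|\le\frac Ch\begin{cases}n_0k^{-2},&|k|\ge2,\\ n_0|k|^{-1/4}+n_1|k|^{-1},&|k|\le2.\end{cases}
\end{equation}
For the time derivative we use
$$|\dot D_2|\le C\omega|D_3|\le C|k|\omega^{-3}\big(h^{-1}n_0+h^{-2}n_1/|k|\big).$$
Since $n_1/|k|\le h^3|k|^{-1/4}$, this yields $|\pt_t\widehat{Q_2}|\le Ch^{-1}\min\{|k|^{-1/4},|k|^{-1}\}$. Hence the $H^1$ norm of $Q_2$, its $C^{0,3/4}$ norm, and $\|X_0Q_2\|_\Gamma$ are all at most $C/h$.

For $Q_1$, \eqref{mbounds} and \eqref{vbounds} show that $\widehat{Q_1}$, $h\,\pt_t\widehat{Q_1}$ and $\pt_k(k\widehat{Q_1})$ are bounded in $L^2(\ud k)$. This proves (ii).

\medskip
\noindent{\em Step 5: proof of (iii).}
The construction of $Q_1$ and $Q_2$ is linear in $g$, and \eqref{Q2} uses only \eqref{gbounds}. Take $g=1$, with $n_0=1$ and $n_1=0$. This corresponds to the boundary values $H(x-z(t))$. Denote the resulting functions by $Q_1^0$ and $Q_2^0$. Then $Q_2^0$ is continuous, and $Q_1^0=\frac\kappa2\Lambda(x-z)$, where $\Lambda$ is the inverse Fourier transform of $\chi/|k|$. By Lemma \ref{lem:S}(ii),
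\begin{equation}\label{Q0}
\frac\kappa2\Lambda(x-z)+Q_2^0=S[z]+\frac1{\pi\gamma(x-z)}\qquad(x\ne z).
\end{equation}
Next apply \eqref{Q2} to $g-1$, with $n_0=\min\{1,|\eps k|^{3/4}\}$ and the original $n_1$. Integrating in $k$ gives
\begin{equation}\label{Q2diff}
\|Q_2-Q_2^0\|_{L^\infty}\le C\eps^{3/4}/h=C\sqrt\eps.
\end{equation}
The function $\pt_k(\widehat{Q_1}-\widehat{Q_1^0})$ has $L^1$ norm at most $C\eps^{3/4}$, so $|Q_1-Q_1^0|\le C\eps^{3/4}/|x-z|$. Finally, by \eqref{phidecay}, $\pt_y\Phi=-1/(\pi\gamma(x-z))+O(\eps)$ on $\Gamma\cap\{|x-z|\ge\frac1{8M}\}$. Together with \eqref{Q0} and \eqref{Q2diff}, this proves (iii).

\medskip
\noindent{\em Step 6: proof of (iv).}
There is a constant $c_\chi$ such that $\Lambda(x)=-\frac1\pi\ln|x|+c_\chi+O(|x|^{3/4})$ for all $x\ne0$. The function $f_x$ is a probability density with $\int|x-z|^{3/4}f_x\le C\eps^{3/4}$. By the H\"older bound on $Q_2$, \eqref{Q2diff}, \eqref{Q0} and Lemma \ref{lem:S}(iii),
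$$\int_\Gamma Q_2f_x=Q_2^0(z,t)+O(\sqrt\eps)=F_0[z]+\frac\kappa{2\pi}\Big(\ln\frac{r_0\eps}\gamma-v^2\Big)-\frac{\kappa c_\chi}2+O(\sqrt\eps).$$
We have $\dot g=-(\dot\gamma/\gamma)k\pt_kg$ and $\dot\gamma=v\kappa$. Parseval's identity and \eqref{constants} give
\begin{align*}
\int_\Gamma Q_1f_x&=\frac\kappa2\iint\Lambda(x-x')f_x(x)f_x(x')\ud x\ud x'-\frac{v^2\kappa}{4\pi}\int\chi\operatorname{sgn}(k)\,\pt_k|g|^2\ud k\\
&=-\frac\kappa{2\pi}\ln\frac{r_0\eps}\gamma+\frac{\kappa c_\chi}2+\frac{v^2\kappa}{2\pi}+O(\eps^{3/4}).
\end{align*}
Adding the two formulas proves (iv).
\end{proof}

\subsection{Superposition of $N$ cores}
Let $U_i,\Phi_i,f_i,G_i,Q_i$ be the functions above for the path $z_i$ and the profile $\phi^{b_i}$. Let $a\in\R^N$ with $|a|\le\frac1{8M}$. A superscript $a$ on a function with index $i$ means that $x$ is replaced by $x-a_i$. Define
\begin{gather*}
x_i=z_i+a_i,\qquad\cU=\sum_ib_iU_i^a,\qquad f=\cU|_\Gamma,\qquad Z_i=-\pt_{a_i}\cU=b_i\pt_xU_i^a,\\
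\cR=\eta\eps\,\pt_tf-\pt_y\cU|_\Gamma+\frac1\eps W'(f)-\sigma.
\end{gather*}
Time derivatives of these functions are always taken at fixed $a$. Thus $\cU$ solves the wave equation, and $\cU=u_\eps^0$ when $a=0$ and $t\le0$.

Let $0\le\chi_0\le1$ be smooth, equal to $1$ on $[-\frac14,\frac14]$ and supported in $(-\frac13,\frac13)$. Put
$$V(x,t)=\sum_iv_i(t)\chi_0\big(M(x-z_i(t))\big),\qquad X=\pt_t+V\pt_x.$$
Then $|V|\le v_*$ and $|\nabla_{x,t}V|\le C$. Also $V=v_i$ for $|x-x_i|\le\frac1{8M}$, and $|x_i-x_j|\ge\frac1{2M}$ for $i\ne j$.

\begin{prop}\label{prop:residual}
For $t\in[0,T]$ and each $i$,
\begin{gather}
|Xf|\le C,\qquad\|XZ_i\|+\|X\pt_tU_i^a\|\le C\lambda,\label{res1}\\
\|\nabla Z_i\|+\|\pt_tZ_i\|\le C\eps^{-1},\qquad\|\pt_tZ_i\|_\Gamma\le Cv_*\eps^{-3/2},\label{res2}\\
\|\cR\|_\Gamma+\|X\cR\|_\Gamma\le L^C/h,\label{res3}\\
\Big|\int_\Gamma\cR Z_i+d_i\Big|\le\sqrt\eps\,L^C+C\lambda^2|a|.\label{res4}
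\end{gather}
\end{prop}

\begin{proof}
On a function with index $i$, write $X=X_0+(V-v_i)\pt_x$, where $X_0=\pt_t+v_i\pt_x$. The second term vanishes near $x_i$. With $r=\gamma_i(x-x_i)/\eps$ and $\varphi=\phi^{b_i}(\cdot,0)$,
\begin{equation}\label{explicit}
X_0f_i^a=\frac{\dot\gamma_i}{\gamma_i}r\varphi'(r),\qquad\eps\pt_tf_i^a=-\gamma_iv_i\varphi'(r)+\eps\frac{\dot\gamma_i}{\gamma_i}r\varphi'(r).
\end{equation}
By \eqref{phidecay}, $\|\nabla^2\Phi_i\|\le C/\eps$, and the $L^2$ norm of $\nabla^2\Phi_i$ on $\{|x-z_i|\ge\frac1{8M}\}$ is at most $C$. Since $U_{xt}=X_0U_x-vU_{xx}$, the bounds \eqref{res1} and \eqref{res2} follow from \eqref{explicit} and Proposition \ref{prop:core}(i).

On $\Gamma$ we have $b_j\pt_y\Phi_j=\eps^{-1}W'(b_jf_j)$. Hence
$$\cR=\eta\eps\pt_tf-\sum_jb_jQ_j^a-\sigma+I,\qquad I:=\frac1\eps\Big(W'(f)-\sum_jW'(b_jf_j^a)\Big).$$
The first three terms satisfy \eqref{res3}, by \eqref{explicit}, Proposition \ref{prop:core}(ii) and \eqref{A1}. Where $x_i$ is the nearest center, $\operatorname{dist}(f_j^a,\Z)+|Xf_j^a|\le C\eps/\jb x$ for all $j\ne i$. Since $W$ is periodic and
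$$XI=\frac1\eps\sum_j\big(W''(f)-W''(b_jf_j^a)\big)b_jXf_j^a,$$
we get $|I|+|XI|\le C/\jb x$. This proves \eqref{res3}.

On $\Gamma$ we have $Z_i=b_i\mu_i$, where $\mu_i=\pt_xf_i^a$ is a probability density with $\mu_i\le C\eps/(\eps^2+|x-x_i|^2)$. In particular $\int\min\{1,|x-x_i|\}\mu_i\le C\eps L$. We test the terms in the definition of $\cR$ one by one.

By \eqref{explicit}, the friction contributes $-\eta\gamma_iv_i/c_0+O(\eta\eps)$. The applied stress contributes $-b_i\sigma(z_i,t)+O(\lambda^2(|a|+\eps L))$. Since $\int_\Gamma\pt_y\Phi_i\,\pt_xf_i=0$, Proposition \ref{prop:core}(iv) shows that the term $-b_i\pt_yU_i^a$ contributes $-F_0[z_i]+O(\sqrt\eps)$.

Let $j\ne i$. On $\{|x-x_j|\le\frac1{4M}\}$ we have $\mu_i\le C\eps$, and the $L^1$ norm of $\pt_yU_j^a$ is at most $C/h$. Elsewhere we use Proposition \ref{prop:core}(iii) and Lemma \ref{lem:S}(i). So $-b_j\pt_yU_j^a$ contributes $-b_ib_jS[z_j](z_i,t)+O(\sqrt\eps+|a|)$.

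Finally, let $e=f-b_if_i^a$. By periodicity, $\int_\Gamma W'(b_if_i^a+e(x_i))\mu_i=0$. For $|x-x_i|\le\frac1{4M}$ we have $|e-e(x_i)|\le C\eps|x-x_i|$. Elsewhere the distance from $e-e(x_i)$ to $\Z$ is at most $C\eps+C\sum_{j\ne i}\min\{1,\eps/|x-x_j|\}$, and $\mu_i\le C\eps\jb x^{-2}$. Hence $\eps^{-1}\int_\Gamma W'(f)\mu_i=O(\eps L)$. Comparing the sum of these contributions with \eqref{defect} gives \eqref{res4}.
\end{proof}

\section{Proof of Theorem \ref{mainthm} and Corollary \ref{maincor}}\label{sec4}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We first suppose that $\ue$ is a strong solution, and we allow $2h$ in place of $h$ in \eqref{initial}.

\medskip
\noindent{\em Step 1: modulation.}
For a curve $a(t)$ with $a(0)=0$, evaluate the functions of Section \ref{sec3} at $a=a(t)$ and put
$$w=\ue-\cU,\qquad p=\pt_t\ue-\pt_t\cU,\qquad\cN^2=\|w\|_\eps^2+\|p\|^2.$$
Here $\pt_t\cU$ is still the derivative at fixed $a$. We have $(w,p)=(w^0,w^1)$ at $t=0$. Writing $w_t,p_t$ for total time derivatives,
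\begin{equation}\label{wp}
\begin{cases}
w_t=p+\sum_i\dot a_iZ_i,\qquad p_t=\Delta w+\sum_i\dot a_i\pt_tZ_i,&y>0,\\
w_y=\eta\eps p+\frac1\eps\big(W'(f+w)-W'(f)\big)+\cR,&y=0.
\end{cases}
\end{equation}
We choose $a$ so that each $\int w\zeta_i$ is constant in time, with $\zeta_i$ centered at $x_i(t)$. This is the ODE
$$\sum_j\dot a_j\,\eps\!\int Z_j\zeta_i+\dot a_i\,\eps\!\int w_x\zeta_i=-\eps\!\int(p+v_iw_x)\zeta_i.$$
Since $\eps\|\zeta_i\|\le C$, the two integrals involving $w$ and $p$, with their factor $\eps$, are $O(\cN)$. As $\pt_xG_j$ vanishes on $\Gamma$, its $L^2$ norm on $\{y\le C\eps\}$ is $O(\eps\lambda)$, by Proposition \ref{prop:core}(i). Therefore
$$\eps\int Z_j\zeta_i=\delta_{ij}\,b_i\gamma_i\int(\pt_x\phi^{b_i})(\gamma_ix,y)\,\zeta+O(\eps\lambda),$$
and the last integral is at least $c$. So there is $c_1>0$ such that the ODE is solvable as long as $\cN<c_1$ and $|a|<\frac1{8M}$. We work on the maximal time interval on which these two bounds hold. On it, by \eqref{scaled},
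\begin{equation}\label{adot}
|\dot a|\le C\cN,\qquad\Big|\int w\zeta_i\Big|\le Ch.
\end{equation}

\medskip
\noindent{\em Step 2: the modulated energy.}
Let $\cW(f,w)=W(f+w)-W(f)-W'(f)w$ and $\mu=\eta v_*\le M^2$. Define $\cH=\cH_1+\cH_2+\cH_3$ by
$$\cH_1=\int\Big(\frac{p^2+|\nabla w|^2}2+Vpw_x\Big),\quad\cH_2=\int_\Gamma\Big(\frac1\eps\cW(f,w)+\cR w\Big),\quad\cH_3=-\mu\eps\int pw_y.$$
The term $\cH_3$ is a Rellich multiplier, needed only when there is friction. Since $\|w\|_\Gamma\le\sqrt\eps\,\cN$ and $\sqrt\eps/h=h$, \eqref{res3} gives
\begin{equation}\label{gain}
\int_\Gamma\big(|\cR|+|X\cR|\big)|w|\le hL^C\cN,\qquad\eps\|\cR\|_\Gamma^2\le h^2L^C.
\end{equation}
Write $p^2+2Vpw_x+w_x^2=(p+Vw_x)^2+(1-V^2)w_x^2$. By Lemma \ref{lem:coercive}, \eqref{scaled}, \eqref{adot} and \eqref{gain}, and after decreasing $c_1$,
\begin{equation}\label{coercive}
c\,\cN^2-h^2L^C\le\cH\le C\cN^2+h^2L^C.
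\end{equation}

\medskip
\noindent{\em Step 3: the derivative of $\cH_1+\cH_2$.}
The integrations by parts below are justified because $\ue$ is strong and because $w$ is the sum of an $H^2$ function and differences of translated layers, whose derivatives of order $j$ decay like $(|x|+y)^{-1-j}$. From $\Delta Z_i=b_i\pt_x\pt_t^2U_i^a$ we get
$$\int\big(\nabla w\cdot\nabla Z_i+Vw_x\pt_tZ_i\big)=b_i\int w_x\,X\pt_tU_i^a-\int_\Gamma w\,\pt_yZ_i.$$
Hence \eqref{wp} and $|\nabla_{x,t}V|\le C$ give
$$\dot\cH_1=-\int_\Gamma w_y(p+Vw_x)+\sum_i\dot a_i\Big\{\int\big(p\,XZ_i+b_iw_x\,X\pt_tU_i^a\big)-\int_\Gamma w\,\pt_yZ_i\Big\}+O(\cN^2).$$
For any integrable density $q$ we have $\frac{\ud}{\ud t}\int_\Gamma q=\int_\Gamma(q_t+Vq_x+V_xq)$. Thus
\begin{align*}
\dot\cH_2={}&\int_\Gamma\Big(\frac{\pt_w\cW}\eps+\cR\Big)\Big(p+Vw_x+\sum_i\dot a_iZ_i\Big)+\int_\Gamma\frac{\pt_f\cW}\eps\Big(Xf-\sum_i\dot a_iZ_i\Big)\\
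&+\int_\Gamma w\Big(X\cR+\sum_i\dot a_i\pt_{a_i}\cR\Big)+\int_\Gamma V_x\Big(\frac\cW\eps+\cR w\Big).
\end{align*}
We now use the identities
\begin{gather*}
\frac{\pt_w\cW}\eps+\cR=w_y-\eta\eps p,\qquad\pt_w\cW-\pt_f\cW=W''(f)w,\\
\pt_{a_i}\cR=-\eta\eps\pt_tZ_i+\pt_yZ_i-\frac{W''(f)}\eps Z_i.
\end{gather*}
In the sum $\dot\cH_1+\dot\cH_2$, the boundary terms that multiply $\dot a_i$ reduce exactly to
$$\int_\Gamma\big(\cR Z_i-\eta\eps\,w\,\pt_tZ_i\big).$$
In particular, no term of size $|\dot a|\cN^2/\eps$ remains. By \eqref{res2}, the second part is $O(\eta v_*\cN)=O(\cN)$. Also $|\cW|+|\pt_f\cW|\le Cw^2$. Using \eqref{res1}, \eqref{res4}, \eqref{adot} and \eqref{gain}, and writing $d=(d_1,\dots,d_N)$, we obtain
\begin{equation}\label{H12}
\dot\cH_1+\dot\cH_2\le-\eta\eps\int_\Gamma p(p+Vw_x)+C\lambda\cN^2+C\cN\big(|d|+\lambda^2|a|+hL^C\big).
\end{equation}

\medskip
\noindent{\em Step 4: the friction term.}
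By \eqref{wp}, \eqref{res2} and \eqref{adot},
$$\dot\cH_3=\frac{\mu\eps}2\int_\Gamma(p^2+w_y^2-w_x^2)-\mu\eps\sum_i\dot a_i\int\big(w_y\pt_tZ_i+p\,\pt_yZ_i\big),$$
and the last sum, with its factor $\mu\eps$, is $O(\cN^2)$. Since $\eta|Vpw_x|\le\frac\mu2(p^2+w_x^2)$, the boundary integrals here and in \eqref{H12} add up to at most
$$-\eta(1-v_*)\eps\int_\Gamma p^2+\frac{\mu\eps}2\int_\Gamma w_y^2.$$
The boundary condition gives $w_y^2\le C(\eta^2\eps^2p^2+\eps^{-2}w^2+\cR^2)$. For small $\eps$ the term in $p^2$ is absorbed, and the other two contribute at most $C\cN^2+h^2L^C$. Therefore
\begin{equation}\label{Hdot}
\dot\cH\le C\lambda\cN^2+C\cN\big(|d|+\lambda^2|a|+hL^C\big)+h^2L^C.
\end{equation}

\medskip
\noindent{\em Step 5: conclusion.}
Put $Y=\cH+\lambda^2|a|^2+h^2L^{C_1}$ with $C_1$ large. By \eqref{coercive}, $Y\ge c(\cN^2+\lambda^2|a|^2+h^2L^{C_1})$. By \eqref{adot} and \eqref{Hdot},
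$$\dot Y\le C\lambda Y+C|d|\sqrt Y.$$
Now $\lambda T=\sqrt L$, $Y(0)\le h^2L^C$, and $\|d\|_{L^1}\le hL^C$ by Lemma \ref{lem:smooth}. Gronwall's lemma gives $\sqrt Y\le he^{C\sqrt L}$. This tends to $0$ with $\eps$, so the maximal interval of Step 1 is all of $[0,T]$, and
\begin{equation}\label{final}
\|\ue-\cU\|_\eps+\|\pt_t\ue-\pt_t\cU\|+|a|+|\dot a|\le\eps^{1/4}e^{C\sqrt L}.
\end{equation}
For general data, use the strong solutions given by Lemma \ref{lem:cauchy}. Their curves $a$ are uniformly Lipschitz, so a subsequence converges uniformly. Then \eqref{final} passes to the limit by lower semicontinuity.

Finally we restore the bars, so that $x_i=\bar z_i+a_i$. Statement (ii) follows from \eqref{final} and Lemma \ref{lem:smooth}. Replacing $\bar\gamma_i$ by $\gamma_i$ changes $f$ by $O(h\sqrt\eps)$ in $L^2(\Gamma)$, so \eqref{final} also gives (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
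In each case we choose $M$ so that \eqref{A1} holds and the limiting motion satisfies \eqref{A2} with room to spare. In (iii) the limiting motion is rest. We estimate $z_i$ on the maximal interval on which \eqref{A2} holds. The estimates show that, for small $\eps$, this is the whole interval. Theorem \ref{mainthm} then transfers them from $z_i$ to $x_i$.

(i) The friction and the stresses $S[z_j]$ are bounded. By Lemma \ref{lem:ode}, $\kappa_i+b_i\sigma_0(z_i,t)$ is $O(1/L)$ in $L^1$. Apply Gronwall's lemma to the pairs $(z_i,\gamma_iv_i)$.

(ii) Let $\nu=(L/2\pi m_0)^{1/2}$. In the time variable $\nu t$ the problem becomes \eqref{maineq}, with friction $\nu\eta$ and final time $\nu T$. Here $v_*=O(1/\nu)$ and $|\dot\beta_j|=O(\nu^{-2})$, so \eqref{Sdef} gives
$$S[z_j](z_i,\cdot)=-\frac1{\pi(z_i-z_j)}+O(1/\nu).$$
Use the last estimate of Lemma \ref{lem:ode} and return to the original time. The paths then satisfy the limiting system with an error $O(1/\nu)$ in $L^1(0,T)$, and with momenta $m_0\gamma_i\dot z_i=m_0\dot z_i+O(\nu^{-2})$. Gronwall's lemma gives the claim.

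(iii) By Lemma \ref{lem:ode}, $\dot\beta$, $v$ and $z_1-z_1^0$ are $O(1/L)$. Hence \eqref{Kbounds} and \eqref{volterra} give
$$\mathcal A\kappa:=\kappa(t)\ln\frac h{t_0\eps}+\int_0^{(t-h)_+}\frac{\kappa(s)}{t-s}\ud s=2\pi\bar\sigma+O(L^{-2}).$$
On $L^1(0,T)$ the integral term has norm at most $L/4+C$, so $\|\mathcal A^{-1}\|\le C/L$. Direct computation gives $\mathcal A1=L_0+\ln\max\{t,h\}$ and $\|\mathcal A(\ln t)-L_0\ln t\|_{L^1}\le C$. Therefore
$$\big\|\kappa-2\pi\bar\sigma\big(L_0^{-1}-L_0^{-2}\ln t\big)\big\|_{L^1}\le CL^{-3}.$$
Integrate in time, and use $\gamma v=v+O(L^{-3})$.
\end{proof}

\end{document}
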